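\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[authoryear,round]{natbib}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sa}{\mathsf{a}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\comp}{comp}
\DeclareMathOperator{\dist}{dist}

\title{The First-Order Transition of the Random-Cluster Model\\ on the Hypercube}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper, we determine the location and the order of the phase transition of the random-cluster model on the $n$-dimensional hypercube, for every real cluster weight $q>2$. We show that the giant component appears discontinuously, already containing a fraction $(q-2)/(q-1)$ of the vertices. The ordered and disordered phases coexist in a window of relative width $2^{-n}$, across which the probability of a giant follows an explicit logistic curve. We then prove a large deviation principle at speed $2^n/n$ for mixtures of the two phases, whose rate function at the transition is a multiple of the Takagi function. We also show that at the transition, the mixing times of the heat-bath dynamics and (for integer $q$) the Swendsen--Wang dynamics are $\exp\{(c_q+o(1))2^n/n\}$, where $c_q=\frac{2(q-2)}{3q}\log(q-1)$. Earlier results on the components of this model required $q$ to be large and stayed away from the transition point.
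\end{abstract}

\section{Introduction}

The \emph{random-cluster model} was introduced by \cite{FK} as a common framework for percolation and the Ising and Potts models. It turns questions about spin correlations into questions about connectivity, and it underlies the cluster algorithms used to simulate these systems (see \cite{Grimmett}).

We consider the model on the hypercube. Its vertex set is $V=\{0,1\}^n$, and its edge set $E$ consists of the pairs that differ in one coordinate. We write $N:=2^n$. The model is the probability distribution
\begin{equation}\label{eq:rc}
\phi_w(A):=\frac{1}{Z}\,w^{|A|}q^{\comp(A)}\quad\text{for }A\subseteq E,
\end{equation}
where $w>0$ is the \emph{edge weight}, $q\ge1$ is the \emph{cluster weight}, and $\comp(A)$ is the number of connected components of $(V,A)$. The edges of $A$ are called open. We denote by $L_1$ and $L_2$ the numbers of vertices in the largest and the second largest components.

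For $q=1$, \eqref{eq:rc} is bond percolation with parameter $p=w/(1+w)$. Settling a conjecture of \cite{ES}, \cite{AKS} proved that a giant component emerges at $p=1/n$, and its density grows continuously from zero. For integer $q\ge2$, giving each component an independent uniform color produces the $q$-state Potts model at inverse temperature $\log(1+w)$. Mean-field theory predicts that for $q>2$ the giant component should appear by a jump. The problem that we settle here is whether this happens on the hypercube, where it happens, and what it costs the system to pass from one phase to the other.

\subsection{Literature Review}

On the complete graph, \cite{BGJ} located the transition for all $q$ and showed that it is discontinuous exactly when $q>2$. The critical window was described by \cite{LL}. On $\mathbb Z^d$ with $d$ large, \cite{BC} proved discontinuity for integer $q\ge3$. On random regular graphs of fixed degree, \cite{HJP} established phase coexistence for large $q$. For regular graphs of fixed degree with few short cycles, \cite{BBC} found the free energy for all $q\ge2$ by comparing the model with a two-spin system. Very recently, \cite{BB} used this comparison to identify the local limits and, on uniform expanders, the giant component. The hypercube is outside the scope of these results: its degree diverges, and it can be cut in half by removing a fraction $1/n$ of its edges.

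Percolation on the hypercube is understood down to its critical window, which has relative width $2^{-n/3}$ (see \cite{HN} and the references there). Much less is known for $q>2$. The closest result is due to \cite{Carlson}, who showed that all components are small when the inverse temperature is a fixed factor below the predicted transition, and that a giant exists when it is a fixed factor above. They need $q$ to be an integer that is large in terms of this factor. For every integer $q$, the limiting free energy follows from the mean-field theorem of \cite{BM}, and it has a corner at the predicted point. That theorem works at the exponential scale $N$, on which a mixture of the two phases costs nothing. It therefore leaves open whether the giant appears at once, or grows through intermediate sizes inside a shrinking window.

First-order transitions are also the main obstruction to cluster algorithms. Exponentially slow mixing of the Swendsen--Wang and related dynamics is known on the complete graph \citep{GJ,BS,GLP} and, for large $q$, on tori of fixed dimension \citep{BCT}. On the hypercube, \cite{Jov} computed the energy barrier for the single-spin Ising dynamics, with $n$ fixed and the temperature tending to zero.

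\subsection{Our contributions}

We treat every real $q>2$. We locate the transition up to a relative error $o(1/n)$, prove that it is discontinuous, and find its window (Theorem \ref{thm:main}). We also find the exact exponential cost of every mixture of the phases (Theorem \ref{thm:ldp}), and the exact exponential rate of the mixing time (Theorem \ref{thm:mix}). To our knowledge, the order of the transition on the hypercube was not known for any fixed $q>2$.

The difficulty is that an interface between the phases costs only $\Theta(N/n)$, so all errors must be $o(N/n)$. We start from the two-spin comparison of \cite{BBC}, in the coupled form used by \cite{BB}, and show that it has this accuracy on the hypercube (Lemma \ref{lem:cycles}). Next, most local fields of the two-spin system are close to optimizers of the mean-field problem (Lemma \ref{lem:mf}). This step follows the low-complexity method of \cite{CD} and \cite{BM}, with which \cite{MMK} proved a concentration result of this type for mean-field Potts models. We need exponentially small error probabilities, so we give a proof. The cost of an interface is then obtained by combining the Gaussian domination bound of \cite{FSS} with a form of the edge-isoperimetric inequality that is stable under $L^2$ perturbations (Lemma \ref{lem:iso}). The resulting constant is sharp. A second application of Gaussian domination gives the sharp upper bound on the mixing time.

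\subsection{Main Results}

Throughout the paper, $q>2$ is a fixed real number, $w$ depends on $n$, and limits are taken as $n\to\infty$. Set $r:=q-1$ and $\nu:=N/n$, and define
\[
\lambda_c:=\frac{2r\log r}{q-2},\qquad \theta_c:=\frac{q-2}{q-1},\qquad
\Delta:=\frac{q-2}{q}\log r,\qquad w_*:=\frac{q-2}{r^{1-2/n}-1}-1 .
\]
The number $w_*$ is the transition point for $n$-regular graphs of large girth \citep{BBC}, and $nw_*\to\lambda_c$. Note that $\lambda_c<q$, because $2r\log r<r^2-1$. For $\lambda\ge\lambda_c$, let $\theta(\lambda)$ be the largest solution of
\begin{equation}\label{eq:theta}
e^{-\lambda\theta}=\frac{1-\theta}{1+r\theta}.
\end{equation}
In particular, $\theta(\lambda_c)=\theta_c$. Our first result describes the largest components.

\begin{theorem}\label{thm:main}
Suppose that $A$ is sampled from \eqref{eq:rc}, and that $nw\to\lambda\in(0,\infty)$.
\begin{enumerate}
\item[(a)] If $\lambda<\lambda_c$, then there is a constant $C$ such that $L_1\le Cn$ with probability tending to $1$.
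\item[(b)] If $\lambda>\lambda_c$, then $L_1/N\to\theta(\lambda)$ and $L_2/N\to0$ in probability.
\item[(c)] There is a sequence $w_c=w_*(1+o(1/n))$, depending only on $q$, with the following property. If $\lambda=\lambda_c$ and $N\log(w/w_c)\to t\in[-\infty,\infty]$, then $L_2/N\to0$ in probability, and
\[
\frac{L_1}{N}\ \xrightarrow{\ d\ }\ \theta_c\cdot\mathrm{Bernoulli}\left(\frac1{1+e^{-\Delta t}}\right).
\]
\end{enumerate}
\end{theorem}

\begin{remark}
By passing to subsequences and using monotonicity in $w$, Theorem \ref{thm:main} gives
\[
\sup_{w>0}\ \phi_w\big(\eps\le L_1/N\le\theta_c-\eps\big)\to0\quad\text{for every }\eps>0 .
\]
Thus no tuning of $w$, however fine, produces a giant of intermediate size.
\end{remark}

\begin{remark}
The theorem also locates the threshold for $1\le q\le2$, at $\lambda=q$. For a fixed ratio $w/q$, the measure \eqref{eq:rc} is stochastically increasing in $q$ \citep[Chapter 3]{Grimmett}. Since $\lambda_c/q\to1$ as $q\downarrow2$, part (a) gives $L_1=O(n)$ for $\lambda<q$. Comparison with percolation gives a giant for $\lambda>q$.
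\end{remark}

We prove Theorem \ref{thm:main} in Section \ref{sec:main}. The next two results quantify the barrier between the phases.

\subsubsection{Mixtures of the two phases}

When $nw\to\lambda_c$, the number of open edges per vertex is asymptotically $\lambda_c/(2q)$ in the disordered phase, and it is larger by $\Delta$ in the ordered phase. The fraction of the cube occupied by the ordered phase is therefore measured by
\[
\sa=\sa(A):=\frac1\Delta\left(\frac{|A|}N-\frac{\lambda_c}{2q}\right).
\]
The \emph{Takagi function} is $T(x):=\sum_{j\ge0}2^{-j}\dist(2^jx,\mathbb Z)$ for $x\in[0,1]$. It is continuous and nowhere differentiable, it vanishes only at $0$ and $1$, and its maximum is $T(1/3)=2/3$.

\begin{theorem}\label{thm:ldp}
Suppose that $n\log(w/w_*)\to s\in\R$. Then under $\phi_w$, the variable $\sa$ satisfies the large deviation principle with speed $2^n/n$ and rate function
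\[
x\mapsto\begin{cases}\Delta\,\big(T(x)-sx+\max\{s,0\}\big)&\text{if }x\in[0,1],\\ \infty&\text{otherwise.}\end{cases}
\]
\end{theorem}

Theorem \ref{thm:ldp} is proved in Appendix \ref{sec:ldp}.

\subsubsection{Mixing times}

The \emph{heat-bath dynamics} stays put with probability $1/2$, and otherwise resamples a uniformly chosen edge given all the others. For integer $q$, the \emph{Swendsen--Wang dynamics} colors the components independently and uniformly with $q$ colors, and then forms a new configuration by opening each monochromatic edge with probability $p=w/(1+w)$. We write $t_{\mathrm{mix}}$ for the total variation mixing time from the worst initial state.

\begin{theorem}\label{thm:mix}
Suppose that $w=w_*(1+o(1/n))$, which holds in particular for $w=w_c$. Then the heat-bath dynamics satisfies
\[
t_{\mathrm{mix}}=\exp\left\{\left(\frac{2(q-2)\log(q-1)}{3q}+o(1)\right)\frac{2^n}{n}\right\}.
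\]
For integer $q\ge3$, the same formula holds for the Swendsen--Wang dynamics.
\end{theorem}

Theorem \ref{thm:mix} is proved in Appendix \ref{sec:mix}. The constant equals $\Delta T(1/3)$. So the bottleneck is already reached when one third of the cube has changed phase, and it is strictly narrower than at the even split, where $T(1/2)=1/2$.

\subsection{Future directions}

We bound $L_1$ only by $o(N)$ in the disordered phase inside the window, and likewise $L_2$ in the ordered phase. We expect both to be $O(n)$. A second question is the mixing time for fixed $\lambda\ne\lambda_c$ near $\lambda_c$, where the critical droplet should occupy a vanishing fraction of the cube. It would also be interesting to treat other Cartesian powers, for which Gaussian domination may be unavailable.

\subsection{Outline of the paper}

Section \ref{sec:main} sets up the two-spin comparison and derives Theorem \ref{thm:main}. Appendices \ref{sec:ldp} and \ref{sec:mix} contain the proofs of Theorems \ref{thm:ldp} and \ref{thm:mix}, neither of which uses Theorem \ref{thm:main}. Appendix \ref{sec:ising} collects the estimates for the two-spin system, and Appendix \ref{sec:comp} those for the components. Appendix \ref{sec:tech} proves the stable isoperimetric inequality and a crude Poincar\'e inequality.

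\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

We begin with notation that is used in all the proofs. We always assume that $nw\to\lambda\in(0,\infty)$. The constants $c,C>0$ may depend on any parameter that is held fixed as $n\to\infty$. For sequences of random variables, we write $X\approx X'$ if for every $\eps>0$ there is $c>0$ such that $|X-X'|>\eps$ has probability at most $e^{-cN}$ for large $n$. We will often use that under $\phi_w$, the conditional probability that an edge is open, given all the others, lies between $w/(q+w)$ and $w/(1+w)$.

For $f,g:V\to\R$, put $\langle f,g\rangle:=N^{-1}\sum_xf_xg_x$, $\|f\|^2:=\langle f,f\rangle$ and $\bar f:=\langle f,1\rangle$. Let $Kf(x)$ be the average of $f$ over the neighbors of $x$. The characters $\chi_S(x):=(-1)^{\sum_{i\in S}x_i}$, $S\subseteq[n]$, satisfy $K\chi_S=\kappa_S\chi_S$ with $\kappa_S:=1-2|S|/n$. By Hoeffding's inequality,
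\begin{equation}\label{eq:count}
\#\{S:|\kappa_S|\ge\delta\}\le2Ne^{-\delta^2n/2}.
\end{equation}
With $\hat f(S):=\langle f,\chi_S\rangle$, define
\[
\I(f,g):=\sum_S|S|\hat f(S)\hat g(S)=\frac1{2N}\sum_{xy\in E}(f_x-f_y)(g_x-g_y),\qquad\I(f):=\I(f,f).
\]

\medskip\noindent\textbf{The two-spin comparison.}
Consider the pairs $(\sigma,A)$ in which $\sigma\in\{\pm1\}^V$ is constant on each component of $A$. Let $\psi$ be the probability measure on such pairs that gives a weight $r$ to each minus vertex, $w$ to each open edge between plus vertices, and $w/r$ to each open edge between minus vertices. Given $\sigma$, the edges are independent. They are open with probability $w/(1+w)$, $w/(r+w)$ or $0$, according as their endpoints are both plus, both minus, or different. The numbers of edges with two plus and two minus endpoints are
\begin{equation}\label{eq:epm}
e_\pm=\frac{nN}8\big(1\pm2\bar\sigma+\langle\sigma,K\sigma\rangle\big).
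\end{equation}
Summing over $A$ therefore shows that the law of $\sigma$ is the Ising model
\begin{equation}\label{eq:ising}
\pi(\sigma)\propto\exp\Big\{J\sum_{xy\in E}\sigma_x\sigma_y+h_n\sum_x\sigma_x\Big\},
\end{equation}
where $J=\frac14\log\big((1+w)(1+w/r)\big)$ and $h_n=\frac n4\log\frac{1+w}{1+w/r}-\frac12\log r$. Note that $h_n=0$ exactly when $w=w_*$, and that
\[
nJ\to b:=\frac{\lambda q}{4r},\qquad h_n\to h:=\frac{q-2}{4r}(\lambda-\lambda_c).
\]

Summing over $\sigma$ instead gives $\psi(A)\propto w^{|A|}\prod_H\big(1+r^{|V(H)|-|E(H)|}\big)$, where $H$ runs over the components of $A$. The factor equals $q$ if $H$ is a tree, and lies in $(1,2]$ otherwise. Hence
\begin{equation}\label{eq:Xi}
\phi_w(A)=\frac{\Xi(A)}{\E_\psi\Xi}\,\psi(A),\qquad1\le\Xi(A)\le q^{Y(A)},
\end{equation}
where $Y(A)$ counts the components that contain a cycle. We use the same density to extend $\phi=\phi_w$ to pairs $(\sigma,A)$. By Lemma \ref{lem:cycles},
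\begin{equation}\label{eq:Ximom}
\E_\psi\,\Xi^t=e^{o(\nu)}\quad\text{for every fixed }t>0.
\end{equation}
So by H\"older's inequality, for each $\eps\in(0,1)$ and uniformly over events $\mathcal A$,
\begin{equation}\label{eq:transfer}
e^{-o(\nu)}\psi(\mathcal A)\le\phi(\mathcal A)\le e^{o(\nu)}\psi(\mathcal A)^{1-\eps}.
\end{equation}
Thus relations $X\approx X'$, and large deviation principles at speed $\nu$, pass from $\psi$ to $\phi$.

\medskip\noindent\textbf{The mean-field problem.}
Let $\M$ be the set of maximizers of
\[
\Psi(t):=\log\big(2\cosh(bt+h)\big)-\frac{bt^2}2 .
\]
They solve $t=\tanh(bt+h)$. As is standard for the Curie--Weiss model, if $h\ne0$ then $\M$ consists of the unique solution with the sign of $h$. If $h=0$ and there is a nonzero solution, then $\M$ consists of the two nonzero solutions. Define $\theta[t]$ by $(1+t)/2=(1+r\theta[t])/q$. This substitution turns $t=\tanh(bt+h)$ into \eqref{eq:theta}. Setting $m:=(q-2)/q$, we have $\theta[-m]=0$, so $-m$ is always a solution. Consequently:
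\begin{itemize}
\item if $\lambda<\lambda_c$, then $\M=\{-m\}$;
\item if $\lambda>\lambda_c$, then $\M$ is a single point $t>0$, and $\theta[t]=\theta(\lambda)$;
\item if $\lambda=\lambda_c$, then $\M=\{\pm m\}$, $\theta[m]=\theta_c$ and $2bm^2=m\log r=\Delta$.
\end{itemize}
To a spin configuration $\sigma$ we attach three functions on $V$:
\begin{equation}\label{eq:uvmu}
u:=\sum_{S:\,\kappa_S\ge n^{-1/4}}\hat\sigma(S)\chi_S,\qquad v:=Ku,\qquad \mu_x:=\text{the point of $\M$ nearest to }v_x,
\end{equation}
with ties broken upwards. Lemma \ref{lem:mf} shows that the local field $K\sigma$ is close to $\mu$.

If $\lambda=\lambda_c$, let $\alpha=\alpha(\sigma)$ be the fraction of vertices with $\mu_x=m$. Lemma \ref{lem:mf} (a) gives $\bar\sigma\approx m(2\alpha-1)$ and $\langle\sigma,K\sigma\rangle\approx m^2$. By \eqref{eq:epm} and Chernoff's bound given $\sigma$,
\begin{equation}\label{eq:aalpha}
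\frac{|A|}N\approx\frac{\lambda_c}{nN}\Big(e_++\frac{e_-}r\Big)\approx\frac{\lambda_c}{2q}+\Delta\alpha,\qquad\text{that is,}\qquad\sa\approx\alpha .
\end{equation}

\medskip\noindent\textbf{The largest components.}
We claim that for every $\lambda$, in $\phi$-probability,
\begin{equation}\label{eq:giant}
\frac{L_1}N-\frac1N\sum_x\theta[\mu_x]\to0\qquad\text{and}\qquad\frac{L_2}N\to0 .
\end{equation}
Let $W_\ell(A)$ be the fraction of vertices in components with at least $\ell$ vertices. Let $A^\xi$ be obtained by keeping each edge of $A$ independently with probability $\xi$. Write $\zeta_\ell(y)$ for the probability that a Poisson$(y)$ Galton--Watson tree has at least $\ell$ vertices, and set
\begin{equation}\label{eq:Theta}
\Theta_{\ell,\xi}(t):=\frac{1+t}2\,\zeta_\ell\Big(\xi\lambda\frac{1+t}2\Big)+\frac{1-t}2\,\zeta_\ell\Big(\xi\lambda\frac{1-t}{2r}\Big).
\end{equation}
Lemma \ref{lem:local} and \eqref{eq:transfer} give $W_\ell(A^\xi)\approx N^{-1}\sum_x\Theta_{\ell,\xi}(\mu_x)$ under $\phi$. We always have $L_1+L_2\le NW_\ell(A)+2\ell$. In the other direction, for $\xi<1$, $\delta>0$ and $\ell$ large, Lemma \ref{lem:sprinkle} gives $L_1/N\ge W_\ell(A^\xi)-4\delta$ with probability tending to $1$. Since $\zeta_\ell$ decreases to the survival probability $\zeta_\infty$, which is continuous, \eqref{eq:giant} follows once we check that $\Theta_{\infty,1}(t)=\theta[t]$ for $t\in\M$.

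With $\theta=\theta[t]$ and $\xi=1$, the two means in \eqref{eq:Theta} are $y_+=\lambda(1+r\theta)/q$ and $y_-=\lambda(1-\theta)/q$. If $\theta=0$, then $\lambda\le\lambda_c<q$ and both are less than $1$. If $\theta>0$, then \eqref{eq:theta} says that $z:=q\theta/(1+r\theta)$ solves $1-z=e^{-y_+z}$. So $\zeta_\infty(y_+)=z$, and $y_-=y_+(1-z)$ is the dual parameter, which is less than $1$. In both cases $\Theta_{\infty,1}(t)=\theta$, and the claim is proved.

\medskip
We now prove the three parts of the theorem.

\medskip\noindent(a) Fix $\lambda'\in(\lambda,\lambda_c)$, and let $\mathcal C$ be the vertex set of the component of a fixed vertex $o$. Suppose that $U\ni o$ has $j$ vertices and spans $e(U)$ edges of the cube. Closing these edges shows that
\[
\phi(\mathcal C=U)=q^{1-j}\sum_Fw^{|F|}\ \phi(\text{all edges meeting $U$ are closed}),
\]
where $F$ runs over the connected spanning edge sets of $U$. The last probability is at most $(1+w/q)^{-nj+e(U)}$. The sum over $F$ is at most $w^{j-1}(1+w)^{e(U)}$ times the number of spanning trees of $U$. Recall that $e(U)\le\frac12j\log_2j$, and that at most $(en)^{j-1}$ trees with $j$ vertices contain $o$. Hence, for $j\le n^2$,
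\begin{equation}\label{eq:small}
\phi(|\mathcal C|=j)\le(enw/q)^{j-1}e^{-j(nw/q-o(1))}\le Ce^{-cj}.
\end{equation}
This holds uniformly for $nw\in[\lambda/2,\lambda']$, because $\lambda'<q$.

Now take $k=n^2$, $\vartheta(w):=\phi_w(|\mathcal C|\ge k)$ and $M(w):=\E_{\phi_w}[1-e^{-|\mathcal C|/k}]$. For the random-cluster model with $q\ge1$ on a transitive graph, \citet[Proposition 3.1]{Hutch} proved that
\[
\sum_e\mathrm{Cov}\big(\one_{|\mathcal C|\ge k},\one_{e\in A}\big)\ge\frac{1-e^{-1}-M}{2M}\,\vartheta .
\]
The left side equals $d\vartheta/d\log w$. At $w':=\lambda'/n$ we have $\vartheta(w')\le\E_\phi W_\ell(A)\to\Theta_{\ell,1}(-m)$ for each $\ell$, so $\vartheta(w')\to0$. By monotonicity and \eqref{eq:small}, $M\le\vartheta+C/k=o(1)$ on the whole interval $[w,w']$. On this interval, the derivative of $\vartheta+(C/k)\log\vartheta$ with respect to $\log w$ is therefore at least $1/4$. Integrating gives
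\[
\frac Ck\log\vartheta(w)\le\vartheta(w')-\frac14\log\frac{w'}w,
\]
so $\vartheta(w)\le e^{-cn^2}$. Together with \eqref{eq:small} and a union bound over $o$, this proves (a).

\medskip\noindent(b) This is \eqref{eq:giant}, since $\theta[\mu_x]=\theta(\lambda)$ for all $x$.

\medskip\noindent(c) By \eqref{eq:aalpha} and \eqref{eq:giant}, it suffices to show that $\sa$ converges in law to the stated Bernoulli variable. The measures $\phi_w$ form an exponential family with sufficient statistic $|A|$. So $\sa$ is stochastically increasing in $w$, and for large $n$ there is a unique $w_c$ with $\phi_{w_c}(\sa>1/2)=1/2$. By Theorem \ref{thm:ldp}, at $w_*e^{s/n}$ this probability tends to $1$ if $s>0$, and to $0$ if $s<0$. Hence $w_c=w_*(1+o(1/n))$.

Suppose that $t$ is finite. By Theorem \ref{thm:ldp} with $s=0$, the distance from $\sa$ to $\{0,1\}$ tends to $0$ in probability under both $\phi_w$ and $\phi_{w_c}$. The density of the first measure with respect to the second is proportional to $e^{(t+o(1))\Delta\sa}$. The odds of $\{\sa>1/2\}$ under $\phi_w$ therefore tend to $e^{\Delta t}$, as required. The cases $t=\pm\infty$ follow by monotonicity, since $\sa\approx\alpha\in[0,1]$. \qed

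\appendix

\section{Proof of Theorem \ref{thm:ldp}}\label{sec:ldp}

Let $\partial X$ be the set of edges with exactly one endpoint in $X\subseteq V$. The edge-isoperimetric inequality of \cite{Harper} states that
\begin{equation}\label{eq:harper}
|\partial X|\ge N\,T(|X|/N),
\end{equation}
with equality for the initial segments of the lexicographic order (see \cite{Lev} for this formulation). An initial segment of density $j/2^k$ depends only on the first $k$ coordinates. So each vertex meets at most $k$ of its boundary edges.

Here $\lambda=\lambda_c$. Let $\pi_0$ be the measure \eqref{eq:ising} with $h_n$ replaced by $0$, and put $\tilde\alpha:=(\bar\sigma+m)/(2m)$. By Lemma \ref{lem:mf}, $\tilde\alpha\approx\alpha$ under both $\pi_0$ and $\pi$. We first show that under $\pi_0$, these variables satisfy the large deviation principle at speed $\nu$ with rate $\Delta T$ on $[0,1]$.

\medskip\noindent\textbf{Upper bound.}
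Let $F\subseteq[0,1]$ be closed, and let $t<\min_FT$. There is $\eps>0$ such that for large $n$,
\[
\alpha\in F\ \text{ and }\ \|v-\mu\|\le\eps\quad\Longrightarrow\quad\I(v)\ge2m^2t .
\]
Otherwise, we could extract a sequence contradicting Lemma \ref{lem:iso}, with $f=v/m$ and $g=\mu/m$. Since $\I(u)\ge\I(v)$, Lemmas \ref{lem:mf} (a) and \ref{lem:gd} (b) give
\[
\pi_0(\alpha\in F)\le e^{-cN}+e^{-(2bm^2t-o(1))\nu}=e^{-(\Delta t-o(1))\nu}.
\]

\medskip\noindent\textbf{Lower bound.}
By the upper bound, $\min\{\alpha,1-\alpha\}\to0$ in probability. By spin-flip symmetry, the event $\{\bar\sigma>0\}$ then has probability tending to $1/2$, and $\alpha\to1$ on this event. Fix a dyadic rational $x\in[0,1]$, and let $X$ be the initial segment of density $x$. By Lemma \ref{lem:mf} (b), conditionally on $\{\bar\sigma>0\}$ we have, in probability,
\[
\bar\sigma\to m,\qquad\frac1N\sum_{y\in X}\sigma_y\to mx,\qquad\frac1N\sum_{yz\in\partial X}\sigma_y\sigma_z\to m^2T(x).
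\]
Reversing the spins outside $X$ is a bijection that multiplies $\pi_0(\sigma)$ by $\exp\{-2J\sum_{yz\in\partial X}\sigma_y\sigma_z\}$. It sends the above configurations to ones with $\tilde\alpha=x+o(1)$. Hence
\[
\pi_0(|\tilde\alpha-x|<\eps)\ge e^{-(\Delta T(x)+o(1))\nu}\quad\text{for every }\eps>0 .
\]
Since $T$ is continuous, this gives the lower bound for all open sets.

\medskip\noindent\textbf{Conclusion.}
The field $h_n$ vanishes at $w_*$, and its derivative in $\log w$ tends to $\frac12\log r$ whenever $nw\to\lambda_c$. So $nh_n\to\frac s2\log r$, and $\pi/\pi_0$ is proportional to $\exp\{(s\Delta\tilde\alpha+o(1))\nu\}$, uniformly in $\sigma$. The variable $\tilde\alpha$ is bounded, and $\min_x(T(x)-sx)=-\max\{s,0\}$. By Varadhan's lemma, $\tilde\alpha$ has the claimed rate function under $\pi$. By \eqref{eq:aalpha} the same holds for $\sa$ under $\psi$, and by \eqref{eq:transfer} under $\phi$. \qed

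\section{Proof of Theorem \ref{thm:mix}}\label{sec:mix}

For a function $f$ of $A$, let $\mathcal E(f):=\sum_e\E_\phi\Var_e(f)$, where $\Var_e$ is the variance given all edges other than $e$. Let $\tau:=\sup_f\Var_\phi(f)/\mathcal E(f)$ be the \emph{Poincar\'e constant}. The spectral gap of the heat-bath dynamics is $\gamma_{\mathrm{HB}}=1/(2|E|\tau)$. For integer $q$, \cite{U12,U14} proved that the gap of the Swendsen--Wang dynamics satisfies
\[
(1-p)\,\gamma_{\mathrm{HB}}\le\gamma_{\mathrm{SW}}\le16|E|\log|E|\cdot\gamma_{\mathrm{HB}} .
\]
For both chains, $c(\gamma^{-1}-1)\le t_{\mathrm{mix}}\le C\gamma^{-1}\log(1/\min_A\phi(A))$, and the logarithm is polynomial in $N$. So it suffices to prove that $\log\tau=(\frac23\Delta+o(1))\nu$.

For the lower bound, take $f=\one_{\sa>1/3}$. Theorem \ref{thm:ldp} with $s=0$ gives $\Var_\phi(f)\ge e^{-o(\nu)}$ and
\[
\mathcal E(f)\le|E|\,\phi\Big(\Big|\sa-\frac13\Big|\le\frac1{\Delta N}\Big)\le e^{-(\frac23\Delta-o(1))\nu}.
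\]

For the upper bound, fix an integer $k\ge1$. Let $U_1,\dots,U_{2^k}$ be the subcubes obtained by fixing the first $k$ coordinates, in lexicographic order. Let $P_j$ be the conditional expectation under $\phi$ given the edges that do not meet $U_j$. In this appendix, $\|\cdot\|_2$ is the norm of $L^2(\phi)$. The proof has three steps.

\medskip\noindent\textbf{Step 1: Hybrid configurations.}
Let $\sigma,\sigma'$ be independent samples from $\pi$. Let $\sigma^j$ agree with $\sigma'$ on $X_j:=U_1\cup\dots\cup U_j$, and with $\sigma$ elsewhere. Take two independent families of uniform random variables indexed by $E$. Generate $A^j$ from the law $\psi(\cdot\mid\sigma^j)$, using the second family for the edges that meet $X_j$ and the first family for the others. Then $A^0$ has law $\psi$ and is independent of $(\sigma',A^{2^k})$. Moreover, $A^{j-1}$ and $A^j$ differ only on edges that meet $U_j$.

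Fix $\eps>0$, put $\delta:=\eps/(10bk)$, and let $\mathcal G:=\{\alpha(\sigma')\ge1-\delta\}$. By Appendix \ref{sec:ldp}, $\mathbb P(\mathcal G)\ge e^{-o(\nu)}$. We claim that for large $n$, every $j$ and every function $G\ge0$,
\begin{equation}\label{eq:hybrid}
\E[G(A^j)\one_{\mathcal G}]\le e^{(\frac23\Delta+\eps)\nu}\,\E_\psi G+e^{-cN}\|G\|_\infty .
\end{equation}

Write $\eta:=\sigma^j$, and let $\eta'$ be the opposite hybrid, equal to $\sigma$ on $X_j$ and to $\sigma'$ elsewhere. Let $F$ be the set of adjacent pairs $(x,y)$ with $x\in X_j$ and $y\notin X_j$. The map $(\sigma,\sigma')\mapsto(\eta,\eta')$ is a bijection, and
\begin{equation}\label{eq:swap}
\pi(\sigma)\pi(\sigma')=\pi(\eta)\pi(\eta')\exp\Big\{J\sum_{(x,y)\in F}(\sigma'_x-\sigma_x)(\sigma'_y-\sigma_y)\Big\}.
\end{equation}
Apply Lemma \ref{lem:mf} (b) to the polynomial
\[
\Gamma=(\sigma'_x-\sigma_x)(\sigma'_y-\sigma_y)-2m(\sigma'_y-\sigma_x).
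\]
If $\mu'_x=\mu'_y=m$, then its value at $(\mu_x,\mu_y,\mu'_x,\mu'_y)$ is $-(m-\mu_x)(m+\mu_y)\le0$. On $\mathcal G$ there are at most $k\delta N$ other pairs in $F$, and each contributes at most $8$. So on $\mathcal G$, outside an exceptional event of probability $e^{-cN}$, the sum in \eqref{eq:swap} is at most
\[
2m\sum_{(x,y)\in F}(\eta'_y-\eta'_x)+9k\delta N .
\]
Now Lemma \ref{lem:gd} (a) with $g=2m\one_{V\setminus X_j}$, and the equality case of \eqref{eq:harper}, give
\[
\sum_{\eta'}\pi(\eta')\exp\Big\{2mJ\sum_{(x,y)\in F}(\eta'_y-\eta'_x)\Big\}\le e^{2Jm^2|\partial X_j|}\le e^{(\frac23\Delta+o(1))\nu}.
\]
Hence the probability that $\sigma^j=\eta$, that $\mathcal G$ occurs and that the exceptional event does not, is at most $e^{(\frac23\Delta+\eps)\nu}\pi(\eta)$. Since $A^j$ has law $\psi(\cdot\mid\sigma^j)$ given $(\sigma,\sigma')$, this proves \eqref{eq:hybrid}.

\medskip\noindent\textbf{Step 2: A Poincar\'e inequality with an error term.}
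We claim that for all fixed $\eps,M>0$, for large $n$ and all functions $g$ of $A$,
\begin{equation}\label{eq:weak}
\Var_\phi(g)\le e^{(\frac23\Delta+3\eps)\nu}\sum_j\|g-P_jg\|_2^2+e^{-M\nu}\|g\|_\infty^2 .
\end{equation}
Put $G_j:=(g-P_jg)^2$. Since $P_jg(A^{j-1})=P_jg(A^j)$, independence and the Cauchy--Schwarz inequality give
\[
\mathbb P(\mathcal G)\Var_\psi(g)\le\E\big[(g(A^0)-g(A^{2^k}))^2\one_{\mathcal G}\big]\le2^{k+1}\sum_j\E\big[(G_j(A^{j-1})+G_j(A^j))\one_{\mathcal G}\big].
\]
We bound the right side by \eqref{eq:hybrid}, and then use $\E_\psi G_j\le e^{o(\nu)}\E_\phi G_j$, which follows from \eqref{eq:transfer}. Finally, by \eqref{eq:Xi},
\[
\Var_\phi(g)\le\E_\phi(g-\E_\psi g)^2\le e^{\eps\nu}\Var_\psi(g)+4\|g\|_\infty^2\,\E_\psi\big[\Xi\,\one_{\Xi>e^{\eps\nu}}\big].
\]
By \eqref{eq:Ximom}, the last expectation is eventually smaller than any fixed power of $e^{-\nu}$. This proves \eqref{eq:weak}.

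\medskip\noindent\textbf{Step 3: Removing the error term.}
Let $P:=P_1\cdots P_{2^k}$. This is the Markov operator that resamples the edges meeting each subcube in turn. Let $E_k$ be the set of the $kN/2$ edges that join different subcubes. Let $\phi_j$ be the random-cluster measure on the graph induced by $U_j$, and write $B_j$ for the part of a configuration $B$ inside $U_j$.

Opening an edge lowers the number of components by $0$ or $1$. So the $j$-th resampling produces the states prescribed by $B$ with probability at most $\phi_j(B_j)w^{|B\cap\partial U_j|}$. Each edge of $E_k$ is resampled twice. Summing over its first value gives the first of the following bounds, and the same observation gives the second:
\begin{align*}
P(A,B)&\le(1+w)^{|E_k|}\,w^{|B\cap E_k|}\prod_j\phi_j(B_j),\\
\phi(B)&\ge(1+w)^{-|E_k|}(w/q)^{|B\cap E_k|}\prod_j\phi_j(B_j).
\end{align*}
Since $\E_\phi\,q^{2|B\cap E_k|}\le(1+q^2w)^{|E_k|}$, the density $P(A,\cdot)/\phi$ has $L^2(\phi)$ norm at most $e^{C\nu}$. Therefore $\|Pf\|_\infty\le e^{C\nu}\|f\|_2$ for all $f$.

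Now let $\E_\phi f=0$ and $\|f\|_2=1$. Put $\rho:=\sum_j\|f-P_jf\|_2$ and $g:=Pf$. The $P_j$ are orthogonal projections, so telescoping gives $\|f-g\|_2\le\rho$, and then $\|g-P_jg\|_2\le2\rho$. If $\rho\le1/2$, then \eqref{eq:weak} with $M>2C$ gives
\[
\tfrac14\le\Var_\phi(g)\le2^{k+2}\rho^2e^{(\frac23\Delta+3\eps)\nu}+o(1).
\]
So in all cases $\rho^2\ge c\,e^{-(\frac23\Delta+3\eps)\nu}$. On the other hand, Lemma \ref{lem:block} gives
\[
\rho^2\le\exp\big\{(\lambda_c(k+1)2^{-k}+o(1))\nu\big\}\,\mathcal E(f).
\]
Hence $\limsup\nu^{-1}\log\tau\le\frac23\Delta+3\eps+\lambda_c(k+1)2^{-k}$. Letting $\eps\to0$ and $k\to\infty$ completes the proof. \qed

\section{Necessary tools for analyzing the two-spin system}\label{sec:ising}

In this appendix, $\pi$ is any Ising model \eqref{eq:ising} with $nJ\to b>0$ and $h_n\to h$. Let $\mathcal U$ be the set of possible values of the function $u$ in \eqref{eq:uvmu}. Each $\hat\sigma(S)$ is a multiple of $1/N$ in $[-1,1]$, so \eqref{eq:count} gives
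\begin{equation}\label{eq:U}
\log|\mathcal U|\le2Ne^{-\sqrt n/2}\log(2N+1)=o(\nu).
\end{equation}

\begin{lem}\label{lem:mf}
\begin{enumerate}
\item[(a)] Under $\pi$, each of $\|v-\mu\|$, $\|K\sigma-\mu\|$ and $\|K\mu-\mu\|$ is $\approx0$. Also, $\bar\sigma\approx\bar\mu$ and $\langle\sigma,K\sigma\rangle\approx\langle\sigma,\mu\rangle\approx\|\mu\|^2$.
\item[(b)] Fix an integer $k$ and a multilinear polynomial $\Gamma$ in four variables. Let $F$ be a deterministic set of ordered pairs of distinct vertices, in which each vertex appears at most $k$ times. If $\sigma,\sigma'$ are independent samples from $\pi$, with associated functions $\mu,\mu'$, then
\[
\frac1N\sum_{(x,y)\in F}\Gamma(\sigma_x,\sigma_y,\sigma'_x,\sigma'_y)\approx\frac1N\sum_{(x,y)\in F}\Gamma(\mu_x,\mu_y,\mu'_x,\mu'_y).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Put $\delta:=n^{-1/4}$ and
\[
D:=\sum_{\kappa_S\ge\delta}\kappa_S(1-\kappa_S)\hat\sigma(S)^2+\sum_{\kappa_S<0}|\kappa_S|\hat\sigma(S)^2 .
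\]
Comparing Fourier coefficients gives $\langle\sigma,K\sigma\rangle\le2\langle\sigma,v\rangle-\|v\|^2-D+\delta$. The exponent in \eqref{eq:ising} is $N(\frac b2\langle\sigma,K\sigma\rangle+h\bar\sigma+o(1))$. By the Gibbs variational principle applied to i.i.d.\ spins, the normalizing constant is at least $e^{N(\max\Psi-o(1))}$. Let $\mathsf P_v$ be the product measure with means $t_x:=\tanh(bv_x+h)$. Combining these facts, uniformly in $\sigma$,
\begin{equation}\label{eq:dom}
\pi(\sigma)\le\mathsf P_v(\sigma)\exp\Big\{-\sum_x\big(\max\Psi-\Psi(v_x)\big)-\frac b2ND+o(N)\Big\},\qquad v=v(\sigma).
\end{equation}

(a) We have $\sum_\sigma\mathsf P_{v(\sigma)}(\sigma)\le|\mathcal U|=e^{o(N)}$. So \eqref{eq:dom} gives $D\approx0$ and $N^{-1}\sum_x(\max\Psi-\Psi(v_x))\approx0$. Since $\Psi$ is continuous and $\Psi(t)/t^2\to-b/2$ as $|t|\to\infty$, for each $\eps>0$ there is $C$ with
\[
\dist(t,\M)^2\le\eps+C(\max\Psi-\Psi(t))\quad\text{for all }t\in\R .
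\]
Hence $\|v-\mu\|\approx0$. The next two claims follow from $\|K\sigma-v\|^2\le D+\delta^2$ and $\|Kv-v\|^2\le D$. Finally, $\bar\sigma=\overline{K\sigma}\approx\bar\mu$, and
\[
\langle\sigma,K\sigma\rangle\approx\langle\sigma,\mu\rangle\approx\langle\sigma,K\mu\rangle=\langle K\sigma,\mu\rangle\approx\|\mu\|^2 .
\]

(b) Fix $u,u'\in\mathcal U$. Under $\mathsf P_v\otimes\mathsf P_{v'}$, the left side has mean $N^{-1}\sum_F\Gamma(t_x,t_y,t'_x,t'_y)$, and changing one spin changes it by $O(1/N)$. By the bounded differences inequality, it deviates from this mean by more than $\eps$ with probability at most $e^{-cN}$, uniformly in $u,u'$. By \eqref{eq:dom} and a union bound over $\mathcal U^2$, the same holds under $\pi\otimes\pi$ with the random $v,v'$. It remains to note that $\mu_x=\tanh(b\mu_x+h)$, so that $\|t-\mu\|\le b\|v-\mu\|\approx0$.
\end{proof}

Part (a) of the next lemma is the Gaussian domination bound of \cite{FSS}. We recall its proof, which is short on the hypercube.

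\begin{lem}\label{lem:gd}
\begin{enumerate}
\item[(a)] For every $g:V\to\R$, we have $\E_\pi\exp\{2JN\I(\sigma,g)\}\le\exp\{JN\I(g)\}$.
\item[(b)] For every fixed $t$, we have $\pi(\I(u)\ge t)\le e^{-(bt-o(1))\nu}$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Put $\mathcal Z(g):=\sum_\sigma\exp\{-JN\I(\sigma-g)+h_nN\bar\sigma\}$. The assertion is that $\mathcal Z(g)\le\mathcal Z(0)$. Split the cube into two halves along a coordinate $i$. The halves interact through the kernel $(y,z)\mapsto\exp\{-\frac J2\sum_x(y_x-z_x)^2\}$, which is positive semidefinite. By the Cauchy--Schwarz inequality, $\mathcal Z(g)^2\le\mathcal Z(g^0)\mathcal Z(g^1)$, where $g^a(x)$ is the value of $g$ at $x$ with $x_i$ reset to $a$. So we can make $g$ independent of $x_i$ without decreasing $\mathcal Z$. After doing this for every $i$, the function is constant, and $\mathcal Z$ equals $\mathcal Z(0)$.

(b) For $g\in\mathcal U$, the event $\{u=g\}$ implies $\I(\sigma,g)=\I(g)$. By (a) and Markov's inequality, its probability is at most $e^{-JN\I(g)}$. Now use \eqref{eq:U} and $JN=(b+o(1))\nu$.
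\end{proof}

\section{Necessary results on the component structure}\label{sec:comp}

The first lemma controls the error in the two-spin comparison.

\begin{lem}\label{lem:cycles}
For every fixed $t>0$, we have $\log\E_\psi e^{tY}=O(Nn^{-4/3})$.
\end{lem}

\begin{proof}
Condition on $\sigma$. The edges are then independent, and each is open with probability at most $w$. We claim that for any such percolation, any vertex $o$ and any integer $k\le n^2$,
\begin{equation}\label{eq:onecycle}
\mathbb P(\text{the component of $o$ has at most $k$ vertices and contains a cycle})\le Ck/n^2 .
\end{equation}

Start from $U=\{o\}$. Repeatedly test an untested edge from $U$ to its complement, and add the endpoint to $U$ if the edge is open. Stop when $|U|=k$ or no such edge remains. The tested open edges form a tree. Let $R$ be the number of other edges of the cube with both endpoints in the final set $U$. The event in \eqref{eq:onecycle} requires an untested edge inside $U$ to be open, so its probability is at most $w\,\E R$.

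Let $a_j$ be the expected number of ordered pairs of vertices of the final $U$ at Hamming distance $j$. For $j\ge1$, a pair $\{y,z\}$ is created when $y$ is already in $U$ and a test of an edge $xz$ with $x\in U$ succeeds. Each test succeeds with conditional probability at most $w$. Given $x$ and $y$, the number of neighbors $z$ of $x$ at distance $j$ from $y$ is at most $n$ if $\dist(x,y)=j-1$. It is $j+1$ if $\dist(x,y)=j+1$, and zero otherwise. The edges counted by $R$ arise in the same way, with $j=1$ and $y\ne x$. Therefore
\[
a_j\le2w\big(na_{j-1}+(j+1)a_{j+1}\big)\qquad\text{and}\qquad\E R\le2wa_2 .
\]
We have $a_0\le k$ and $a_4\le k^2\le kn^2$. The case $j=3$ gives $a_3\le C(a_2+kn)$. The case $j=2$ then gives $a_2\le C(a_1+k)$ for large $n$, and the case $j=1$ gives $a_1\le Ck+Ca_2/n$. So $a_2\le Ck$, which proves \eqref{eq:onecycle}.

For $\ell\in\{1,n^{2/3}\}$, let $Y_\ell$ count the components that contain a cycle and have between $\ell$ and $\ell n^{2/3}$ vertices. Then $Y\le Y_1+Y_{n^{2/3}}+Nn^{-4/3}$, and by the Cauchy--Schwarz inequality it suffices to treat each $Y_\ell$. Mark the vertices independently with probability $1/\ell$, and let $Y'$ count the components in $Y_\ell$ that contain a mark. Each does so with probability at least $1/2$. So Jensen's inequality gives $\E e^{tY_\ell}\le\E e^{2tY'}$.

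Given the marks, reveal the components of the marked vertices one at a time. Each new component is a cluster of independent percolation on the vertices not yet revealed. By \eqref{eq:onecycle}, it contributes to $Y'$ with conditional probability at most $C\ell n^{-4/3}$. Averaging over the marks gives $\E e^{2tY'}\le(1+Ce^{2t}n^{-4/3})^N$, as required.
\end{proof}

\begin{lem}\label{lem:local}
For fixed $\ell\ge1$ and $\xi\in(0,1]$, we have $W_\ell(A^\xi)\approx N^{-1}\sum_x\Theta_{\ell,\xi}(\mu_x)$ under $\psi$.
\end{lem}

\begin{proof}
Given $\sigma$, the edges of $A^\xi$ are independent, and changing one of them changes $NW_\ell$ by at most $2\ell$. The edge-exposure martingale has bounded increments and predictable variance at most $4\ell^2w|E|=O(N)$. So Freedman's inequality gives $W_\ell(A^\xi)\approx\E[W_\ell(A^\xi)\mid\sigma]$.

To compute this mean, fix a vertex $o$. Put $y_o:=\xi\lambda(1+\mu_o)/2$ if $\sigma_o=1$, and $y_o:=\xi\lambda(1-\mu_o)/(2r)$ otherwise. Explore the component of $o$ breadth first, until it is exhausted or at least $\ell$ vertices have been found. Every explored vertex $x$ has $\sigma_x=\sigma_o$. Its number of new neighbors is a sum of independent Bernoulli variables with parameters at most $w$. So its law is within total variation distance $\lambda|K\sigma(x)-\mu_o|+o(1)$ of Poisson$(y_o)$. Also, $x$ is explored with probability at most $\sum_{j<\ell}(nw)^jK^j(o,x)$.

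Let $(Z_j)$ be a stationary simple random walk on the cube. Averaging over $o$, we obtain
\begin{align*}
\Big|\E[W_\ell(A^\xi)\mid\sigma]-\frac1N\sum_o\zeta_\ell(y_o)\Big|
&\le o(1)+C\sum_{j<\ell}\E\big[\,|K\sigma(Z_j)-\mu_{Z_0}|\ \big|\ \sigma\big]\\
&\le o(1)+C\|K\sigma-\mu\|+C\|K\mu-\mu\|^{1/2}.
\end{align*}
The last step uses that one step of the walk changes $\mu$ by $2\langle\mu,\mu-K\mu\rangle$ in mean square. The right side is $\approx0$ by Lemma \ref{lem:mf} (a).

Finally, $\zeta_\ell(y_o)-\Theta_{\ell,\xi}(\mu_o)$ equals $\sigma_o-\mu_o$ times a fixed function of $\mu_o$. This function is affine on $\M$, because $|\M|\le2$. So the average of the difference over $o$ is a linear combination of $\bar\sigma-\bar\mu$ and $\langle\sigma-\mu,\mu\rangle$, both of which are $\approx0$.
\end{proof}

The next lemma adapts the sprinkling method of \cite{AKS}. We cannot raise $w$, since that might cross the transition. Instead, we thin the configuration and then restore the deleted edges.

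\begin{lem}\label{lem:sprinkle}
Fix $\xi\in(0,1)$ and $\delta>0$. If $\ell$ is a sufficiently large constant, then $L_1(A)/N\ge W_\ell(A^\xi)-4\delta$ with $\phi$-probability tending to $1$.
\end{lem}

\begin{proof}
Given $A^\xi$, the law of $A$ is proportional to $((1-\xi)w)^{|A|}q^{\comp(A)}$ on $\{A\supseteq A^\xi\}$. Each edge is then open with conditional probability at least $2c_0/n$ given the others, for a constant $c_0>0$. So there is a coupling in which $A\supseteq A^\xi\cup B_1\cup B_2$, where $B_1,B_2$ are independent percolations with parameter $c_0/n$, independent of $A^\xi$. Condition on $A^\xi$, and call its components with at least $\ell$ vertices \emph{seeds}. Put $s:=\exp(n^{2/3})$.

\emph{First round.} Let $X$ be the union of the seeds whose component in $A^\xi\cup B_1$ has fewer than $s$ vertices. We show that $|X|\le\delta N$ with probability tending to $1$. Suppose that $|X|>\delta N$, and split $X$ into classes $X_1,X_2,\dots$ according to these components. By \eqref{eq:count}, for every $\eps>0$,
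\[
\|K\one_{X_i}\|^2\le\big(\eps^2+2se^{-\eps^2n/2}\big)|X_i|/N .
\]
So $\sum_i\|K\one_{X_i}\|^2=o(1)$, whereas $\|K\one_X\|^2\ge\delta^2$. Assigning the classes at random to two sides, we find disjoint unions of seeds $X',X''$ that are not connected by $B_1$ and satisfy $\langle K\one_{X'},K\one_{X''}\rangle\ge\delta^2/5$.

Fix a disjoint pair satisfying this inequality. A vertex $z$ has $B_1$-edges to both $X'$ and $X''$ with probability at least $c\,K\one_{X'}(z)K\one_{X''}(z)$, where $c$ does not depend on $\ell$. These events are independent for vertices $z$ of the same parity. So the pair is unconnected with probability at most $e^{-c\delta^2N/10}$. There are at most $3^{N/\ell}$ pairs, and the union bound succeeds if $\ell$ is large.

\emph{Second round.} Condition also on $B_1$, and let $U$ be the union of the components of $A^\xi\cup B_1$ with at least $s$ vertices. By the first round, we may assume that $|U|\ge N(W_\ell(A^\xi)-\delta)$. Suppose that $L_1(A)<|U|-3\delta N$. Then these components can be grouped into two sets $X',X''$, each of size at least $\delta N$, that are not connected by $B_2$. There are at most $2^{N/s}$ groupings.

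Fix one of them. By concentration of measure on the cube, at least $\delta N/2$ vertices of $X'$ lie within distance $d:=C\sqrt n$ of $X''$. Among these we can choose $\delta N/(2(n+1)^{2d})$ vertices at mutual distance more than $2d$. Their shortest paths to $X''$ are disjoint, and each is open in $B_2$ with probability at least $(c_0/n)^d$. So $X'$ and $X''$ are unconnected with probability at most $\exp\{-Ne^{-C\sqrt n\log n}\}$. This is $o(2^{-N/s})$, and the lemma follows.
\end{proof}

\section{Other Technical Lemmas}\label{sec:tech}

The following lemma is the stable form of \eqref{eq:harper} used in Appendix \ref{sec:ldp}. The first half of its proof shows that $g$ is close to a function of boundedly many coordinates. This also follows from the theorem of \cite{Bourgain}. We give a direct argument, adapted from \cite{Friedgut}.

\begin{lem}\label{lem:iso}
Along a sequence of $n\to\infty$, let $g:V\to\{\pm1\}$ and $f:V\to\R$ satisfy $\|f-g\|\to0$ and $|\{g=1\}|/N\to x$. Then $\liminf\I(f)\ge2T(x)$.
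\end{lem}

\begin{proof}
Passing to a subsequence, we may assume that $\I(f)\le M$ for a constant $M$. For $B\subseteq[n]$, let $y^B$ be the vertex $y$ with the coordinates in $B$ flipped, and put
\[
D_Bf(y):=\frac{f(y)-f(y^B)}2=\sum_{S:\,|S\cap B|\text{ odd}}\hat f(S)\chi_S(y).
\]
The numbers $I_i:=\|D_{\{i\}}f\|^2$ sum to $\I(f)$. Relabel the coordinates so that they are decreasing. Fix $k\ge2$, so that $I_i\le M/k$ for $i>k$.

Let $B$ contain each $i>k$ independently with probability $1/k$, and put $R:=\sum_{i\in B}I_i$. Then $\|D_Bg\|\le\sqrt R+\|f-g\|$ and $\E R^2\le2M^2/k^2$. The function $D_Bg$ takes values in $\{0,\pm1\}$. So the hypercontractive inequality \citep[Chapter 9]{OD} gives
\[
\sum_{S:\,|S\cap B|\text{ odd}}3^{-|S|}\hat g(S)^2\le\|D_Bg\|_{4/3}^2=\|D_Bg\|^3 .
\]
If $S\not\subseteq[k]$, then $|S\cap B|$ is odd with probability at least $1/k$. Averaging over $B$ yields
\[
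\limsup_n\sum_{S\not\subseteq[k]}3^{-|S|}\hat g(S)^2\le k\,(2M^2/k^2)^{3/4}\le2M^{3/2}k^{-1/2}.
\]
Also, $\limsup_n\sum_{|S|>\ell}\hat g(S)^2\le M/\ell$ for every $\ell$. Let $g_k$ be the conditional expectation of $g$ given the first $k$ coordinates. The last two bounds imply that
\begin{equation}\label{eq:junta}
\lim_{k\to\infty}\limsup_n\|g-g_k\|=0 .
\end{equation}

For fixed $k$ we have $\I(f)\ge\sum_{i\le k}\|D_{\{i\}}g\|^2-o(1)$. By Jensen's inequality, $\|D_{\{i\}}g\|^2=\|D_{\{i\}}g\|_1\ge\|D_{\{i\}}g_k\|_1$ for $i\le k$. Integrating over level sets and using \eqref{eq:harper},
\[
\I(f)+o(1)\ge\frac1N\sum_{yz\in E}|g_k(y)-g_k(z)|=\frac1N\int_{-1}^1|\partial\{g_k>t\}|\,dt\ge\int_{-1}^1T\Big(\frac{|\{g_k>t\}|}N\Big)dt .
\]
The sets $\{g_k>t\}$ and $\{g=1\}$ differ in at most a fraction $\|g-g_k\|^2/(1-|t|)^2$ of the vertices. Let $n\to\infty$ and then $k\to\infty$. By \eqref{eq:junta} and the continuity of $T$, the last integral tends to $2T(x)$.
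\end{proof}

The final lemma was used in Step 3 of Appendix \ref{sec:mix}, whose notation we keep.

\begin{lem}\label{lem:block}
If $w\le1$, then for every $j$ and every $f$,
\[
\|f-P_jf\|_2^2\le(6|E|)^{n+1}(1+w)^{(k+1)2^{-k}N}\,\mathcal E(f).
\]
\end{lem}

\begin{proof}
Let $\phi'$ be $\phi$ conditioned on the states of some edges. Let $F$ be a set of the remaining edges, and let $\phi''$ be $\phi'$ conditioned on all edges of $F$ being closed. Write $\mathcal E',\mathcal E''$ for their Dirichlet forms and $\tau',\tau''$ for their Poincar\'e constants, and put $\Lambda:=(1+w)^{|F|}$. We claim that
\begin{equation}\label{eq:cut}
\tau'\le6|E|\,\Lambda\max\{\tau'',1\}.
\end{equation}

Let $A$ have law $\phi'$. Any $F'\subseteq F$ is closed with probability at least $1/\Lambda$ given the other edges, so the law of $A\setminus F'$ is at most $\Lambda\phi'$. Also, $\E(f(A)-f(A\setminus\{e\}))^2\le2\,\E\Var_e(f)$. Deleting the edges of $F$ one at a time therefore gives
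\[
\E\big(f(A)-f(A\setminus F)\big)^2\le2|F|\Lambda\,\mathcal E'(f).
\]
Moreover,
\[
\E\big(f(A\setminus F)-\E_{\phi''}f\big)^2\le\Lambda\,\phi'(F\text{ is closed})\,\tau''\mathcal E''(f)\le\Lambda\tau''\mathcal E'(f).
\]
These two bounds imply \eqref{eq:cut}.

Now condition on the edges that do not meet $U_j$, and apply \eqref{eq:cut} with $F=\partial U_j$, which has $k|U_j|$ edges. This leaves the random-cluster measure on a cube of dimension $n-k$. In a cube of dimension $d$, closing the $2^{d-1}$ edges in one direction leaves two independent copies of the measure in dimension $d-1$. The Poincar\'e constant of a product is the maximum over its factors. So $n-k$ further applications of \eqref{eq:cut} bound the Poincar\'e constant of the conditional measure by $(6|E|)^{n+1}(1+w)^{(k+1)|U_j|}$. Averaging over the conditioning proves the lemma.
\end{proof}

\end{document}
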